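\documentclass[a4paper,12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dt}{\partial_t}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\pf}[1]{\medskip\noindent{\it #1:}}
\newcommand{\fin}{\hfill$\Box$\medskip}

\title{On the semi-geostrophic equations in physical space\\
with unbounded dual density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct global Eulerian solutions of the semi-geostrophic equations in a
bounded convex domain when the initial dual density is compactly supported and
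lies only in $L^p$, with $p>3$ in dimension three and $p>3/2$ in dimension
two. The exponent $3/2$ cannot be lowered: below it there are data with no
solution whose velocity stays bounded in $L^1_{loc}$. The proofs rest on
estimates for the linearized Monge-Amp\`ere equation that need no pointwise
bound on the determinant.
\end{abstract}

\section{Introduction}

\subsubsection*{The semi-geostrophic system}
Let $d\in\{2,3\}$ and let $\Omega\subset\R^d$ be open, bounded and convex.
Put $Jx=(-x_2,x_1)$ if $d=2$ and $Jx=(-x_2,x_1,0)$ if $d=3$. The
semi-geostrophic equations describe large scale atmospheric flows (see
\cite{Cu}). The unknowns are a potential $P_t$, convex in $x$, and a velocity
$u_t$, with
\begin{equation}\label{SG}
\dt\nabla P+D^2P\,u=J(\nabla P-x),\qquad \nabla\cdot u=0,\qquad
u\cdot n|_{\partial\Omega}=0 .
\end{equation}
The \emph{dual density} $\rho_t$ is the push-forward of the Lebesgue measure
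of $\Omega$ by $\nabla P_t$. If $\Psi_t$ is the Legendre transform of $P_t$,
then formally
\begin{equation}\label{dual}
\dt\rho+\nabla\cdot\big(\rho\,J(y-\nabla\Psi)\big)=0,\qquad
\det D^2\Psi=\rho ,
\end{equation}
and all the $L^p$ norms of $\rho$ are conserved. Benamou and Brenier
\cite{BB} found global weak solutions of (\ref{dual}). For compactly supported
$\rho_0\in L^p$, $p>1$, Cullen and Feldman \cite{CF} built from such solutions
a measure preserving flow in $\Omega$; the case $p=1$ is in \cite{FLL}. This
flow is not known to have a velocity. Whether (\ref{SG}) itself can be solved
for $L^p$ data was left open.

\subsubsection*{Unbounded densities}
Loeper \cite{Lo} showed, by an energy estimate for the linearized
Monge-Amp\`ere equation, that the velocity is a bounded measure when $\rho$ is
bounded. Ambrosio, Colombo, De Philippis and Figalli \cite{ACDF1,ACDF2}
combined his estimate with the $W^{2,1}$ theory of \cite{DF}, and solved
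(\ref{SG}) for densities that are bounded above, and locally bounded away from
zero on the whole dual space.

Since $\rho(\nabla P)=1/\det D^2P$, the upper bound means that the potential
vorticity $\det D^2P$ stays away from zero. Here we remove it. We show that
(\ref{SG}) has global solutions for $\rho_0\in L^p$ when $p$ is large enough,
and that it may have none when $p$ is small. In the plane we find the critical
exponent, which is $3/2$.

\subsection{Heuristics}
In this subsection all functions are taken to be smooth. We write $H=D^2P$ and
$A=H^{-1}$.

\subsubsection*{The energy estimate}
At a fixed time, (\ref{SG}) splits the field $F=J(\nabla P-x)$ as
$Hu+\nabla\pi$, with $u$ divergence free and $\pi=\dt P$. This is the
decomposition of \cite{Lo}. Testing it against $u$ and using the
Cauchy-Schwarz inequality twice gives
$\|u\|_{L^1}\le\|F\|_{L^\infty}\int_\Omega\tr A$. Now
$\int_\Omega \tr A=\int\rho\,\Delta\Psi$, which convexity controls when $\rho$
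is bounded. No $L^p$ norm with $p<\infty$ can do the same. For
$P=|x_2|^a(c+x_1^2)$, with $c$ large and $a>1$ close to $1$, the density is in
$L^p$ while $\tr A\ge\frac12|x_2|^{-a}$ is not integrable.

\subsubsection*{The rotational part of the velocity}
We keep the energy estimate, but apply it to smaller pieces. The term
$J\nabla P$ produces a rigid rotation and a correction that can be bounded
independently of $\rho$. What remains is
\[
Hu+\nabla\pi=-Jx .
\]
Here the antisymmetric part of $H\,Du$ is the constant matrix $-J$. This
yields a bound on $\|u\|_{L^2}^2$ by the integral of a $2\times2$ minor of
$A$. In dimension three we replace $H$ by $H+sI$, which makes that integral
finite, and we sum the energy estimates of the increments as $s$ decreases
dyadically to $0$.

In dimension two, $u=J\nabla\psi$ with $\cof H:D^2\psi=-2$. In a long thin
region where $\rho(\nabla P)$ is large, one finds eddies with speed of order
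$\rho(\nabla P)^{1/2}$. This suggests that $\int|u|$ is governed by
$\int_\Omega\rho(\nabla P)^{1/2}dx=\int\rho^{3/2}dy$. To get down to that
exponent we use the energy estimate between two level curves of the Green
function.

\section{Results}

\subsubsection*{Notations}
$B_R$ is the open ball of radius $R$ centered at $0$, $n$ is the outer normal,
and $(Du)_{ij}=\partial_ju_i$. The norm of a matrix is the Hilbert-Schmidt
norm. A domain is called \emph{smooth and uniformly convex} if its boundary is
$C^\infty$ with positive principal curvatures.

\begin{defi}\label{weak}
A \emph{weak Eulerian solution} with datum $P_0$ is a pair $(P,u)$ such that
\begin{enumerate}
\item each $P_t$ is convex, and $t\mapsto\nabla P_t$ is continuous from
$[0,\infty)$ to $L^1_{loc}(\Omega)$ with value $\nabla P_0$ at $t=0$;
\item for all $T>0$ and $\omega\subset\subset\Omega$, $\nabla P$ is bounded on
$(0,T)\times\omega$ and $u\in L^\infty(0,T;L^1(\omega))$;
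\item for a.e. $t$, $\int u_t\cdot\nabla\zeta=0$ for all
$\zeta\in C_c^\infty(\Omega)$;
\item for all $\varphi\in C^\infty_c([0,\infty)\times\Omega;\R^d)$,
\[
\int_0^\infty\!\!\int_\Omega\nabla P\cdot\big(\dt\varphi+(u\cdot\nabla)\varphi\big)
+J(\nabla P-x)\cdot\varphi\;dx\,dt+\int_\Omega\nabla P_0\cdot\varphi(0)\,dx=0 .
\]
\end{enumerate}
It \emph{satisfies the boundary condition} if $u_t\in L^1(\Omega)$ and point 3
holds for all $\zeta\in C^\infty(\bar\Omega)$.
\end{defi}
This is the notion of \cite{ACDF2}, except that we require continuity in time,
and bounds that hold down to $t=0$.

\begin{theo}\label{main3}
Let $d=3$ and $3<p<\infty$. Let $P_0$ be convex and Lipschitz on $\Omega$,
with $\rho_0\in L^p$. Then there is a global weak Eulerian solution with datum
$P_0$ such that:
\begin{enumerate}
\item for all $t$, $P_t$ is Lipschitz and
$\|\rho_t\|_{L^p}\le\|\rho_0\|_{L^p}$;
\item $u\in L^\infty(0,T;L^q(\omega))$ for all $T>0$,
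$\omega\subset\subset\Omega$ and $1\le q<2(p-1)/(p+1)$;
\item if $\Omega$ is smooth and uniformly convex, one can take $\omega=\Omega$
in point 2, and the boundary condition is satisfied.
\end{enumerate}
\end{theo}

\begin{theo}\label{main2}
Let $d=2$ and $3/2<p<\infty$. Let $P_0$ be convex and Lipschitz on $\Omega$,
with $\rho_0\in L^p$. Then the conclusions of Theorem \ref{main3} hold, with
$1\le q<2p-2$ if $p<2$, and with $q=2$ if $p\ge2$.
\end{theo}

\begin{theo}\label{non}
Let $1\le p<3/2$ if $d=2$, and $1\le p<2$ if $d=3$. On every bounded convex
open set $\Omega$ there is a convex $P_0\in C^1(\bar\Omega)$ with
$\rho_0\in L^p$ that is not the datum of any weak Eulerian solution, on any
time interval $[0,T)$.
\end{theo}

\noindent{\it Remark:} We do not decide the case $p=3/2$ in dimension two, nor
the range $2\le p\le3$ in dimension three. Theorem \ref{non} uses the bound on
$u$ near $t=0$ in Definition \ref{weak}, and says nothing about velocities
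that are merely integrable in time.

\subsection{Related results}

\subsubsection*{Solutions in physical space}
The closest results are \cite{ACDF1}, on the two-dimensional torus with
$0<\lambda\le\rho_0\le\Lambda$, and \cite{ACDF2}, on convex domains of $\R^3$
with $\rho_0\in L^\infty$, $1/\rho_0\in L^\infty_{loc}(\R^3)$ and a decay
condition. Compactly supported data are raised as a problem in \cite{ACDF2};
the $W^{2,1}$ estimate used there fails once $\rho$ may vanish \cite{Mo}. We
need neither of the two pointwise bounds on $\rho_0$. Mooney and Sen \cite{MS}
have recently studied the local boundedness of the velocity of uniformly
rotating solutions. In the negative direction, Feldman and Tudorascu \cite{FT}
showed that Eulerian solutions with mild time regularity cannot have atoms in
dual space. Theorem \ref{non} gives an obstruction among absolutely continuous
data.

\subsubsection*{The linearized Monge-Amp\`ere equation}
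The use of sections for this equation goes back to Caffarelli and Guti\'errez
\cite{CG}. Its Green function was estimated by Tian and Wang \cite{TW}. Le
\cite{Le} bounded the gradient of the Green function in the plane and applied
the bound to (\ref{dual}); see \cite{CGLWZ} for dimension three. These works
assume that the determinant lies between two positive constants, or a doubling
type condition. Propositions \ref{saddle} and \ref{decay} below assume nothing
of the kind.

Proposition \ref{L2} is a Bochner type identity. It extends the inequality
$\tr(Du)^2\ge0$, valid when $Hu$ is a gradient, to fields with a prescribed
curl. That inequality is not ours. It is central in the work of Han and Zhu
\cite{HZ} on the stability of optimal transport; see also \cite{LM,OA}.

\section{Some preliminary results}

\subsection{The Monge-Amp\`ere equation}
\begin{theo}\label{reg}
Let $\Omega$ be smooth and uniformly convex. Let $\rho$ be a density on $B_R$
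of mass $|\Omega|$, lying between two positive constants. Let $\nabla\Psi$ be
the Brenier map \cite{Br} from $\rho$ to the Lebesgue measure of $\Omega$, and
let $P$ be the Legendre transform of $\Psi$.
\begin{enumerate}
\item $\Psi\in C^1(B_R)$.
\item If $\rho\in C^\infty(\bar B_R)$, then $\nabla P$ is a $C^\infty$
diffeomorphism of $\bar\Omega$ onto $\bar B_R$.
\item If $\rho$ is also smooth with respect to a parameter $t$ in a compact
interval, then $t\mapsto\nabla P_t$ is $C^1$ with values in $C^1(\bar\Omega)$.
\end{enumerate}
\end{theo}
Point 1 is in \cite{Ca1} and point 2 in \cite{Ca2,U}. Point 3 follows from the
implicit function theorem; see \cite[Proposition 4.1]{Lo} and its proof.

\subsection{Decomposition of vector fields}
Let $R\ge1$. We call $(\Omega,P)$ a \emph{regular pair} if $\Omega$ is smooth
and uniformly convex, $\bar\Omega\subset B_R$, $P\in C^\infty(\bar\Omega)$,
$H=D^2P>0$ on $\bar\Omega$, and $|\nabla P|\le R$. We then set
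\[
A=H^{-1},\qquad r=\frac1{\det H}=\rho(\nabla P),\qquad
\Psi(y)=\sup_{x\in\Omega}\{x\cdot y-P(x)\}.
\]
The change of variables $y=\nabla P(x)$ gives
$\int_\Omega r^{p-1}dx=\int\rho^p\,dy$. The functions $P$ and $\Psi$ are
convex and $R$-Lipschitz, so by the divergence theorem
\begin{equation}\label{hess}
\int_\Omega\tr H\le C(R),\qquad
\int_\Omega\frac{\tr A}{r}\,dx=\int_{\nabla P(\Omega)}\Delta\Psi\,dy\le C(R).
\end{equation}

For $F\in C^\infty(\bar\Omega;\R^d)$, the conormal problem for
$\nabla\cdot(A\nabla\pi)=\nabla\cdot(AF)$ gives a unique smooth field $u=TF$
with
\[
Hu+\nabla\pi=F,\qquad\nabla\cdot u=0,\qquad u\cdot n=0 .
\]
The energy estimate of \cite[Section 5]{Lo} reads
\begin{equation}\label{energy}
\begin{gathered}
\int_\Omega u\cdot Hu=\int_\Omega F\cdot u\le\int_\Omega F\cdot AF,\\
\Big(\int_\Omega|u|\Big)^2\le\int_\Omega\tr A\,\int_\Omega u\cdot Hu .
\end{gathered}
\end{equation}

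\subsection{Elliptic equations in the plane}
For a regular pair with $d=2$ we put
\[
Lv=\nabla\cdot(\cof H\,\nabla v)=\cof H:D^2v,\qquad \cof H=J^THJ .
\]
Thus $\curl(HJ\nabla v)=Lv$. If $Lv=0$, then $\det D^2v\le0$.

\begin{lemma}\label{rado}
Let $v$ be a non-constant solution of $Lv=0$ in a connected open set
$\Omega'\subset\Omega$.
\begin{enumerate}
\item Each critical point $x_0$ of $v$ is isolated and has index at most $-1$.
Around $x_0$, the function $v-v(x_0)$ takes alternating signs on $2k\ge4$
sectors.
\item Suppose that $\Omega'$ is convex, that $v\in C(\bar\Omega')$, and that
each of the sets $\{v>0\}$, $\{v<0\}$ meets $\partial\Omega'$ in a connected or
empty set. Then $v$ and $\nabla v$ have no common zero in $\Omega'$.
\end{enumerate}
\end{lemma}
\pf{Proof} Point 1 is due to Hartman and Wintner \cite{HW}. Point 2 is a
classical argument of Rad\'o. At a common zero, take four consecutive sectors.
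By the maximum principle, each can be joined to $\partial\Omega'$ by a path on
which $v$ keeps its sign. Hence the two positive sectors are joined in
$\{v>0\}$ and the two negative ones in $\{v<0\}$. These two paths must meet by
the Jordan curve theorem, which is absurd. \fin

Let $G=G(\cdot,z)$ be the Green function: $-LG=\delta_z$, and $G=0$ on
$\partial\Omega$. We use the following classical facts. $G$ is positive in
$\Omega$ and smooth on $\bar\Omega\setminus\{z\}$, and $\nabla G\neq0$ on
$\partial\Omega$. As $x\to z$, $G\to+\infty$ and, for some $c>0$,
\begin{equation}\label{pole}
\begin{gathered}
\nabla G=-c\,\frac{H(z)(x-z)}{(x-z)\cdot H(z)(x-z)}+o(|x-z|^{-1}),\\
D^2G=O(|x-z|^{-2}).
\end{gathered}
\end{equation}
The constants in (\ref{pole}) will not enter our bounds.

\section{Approximation by smooth functions}

Our estimates depend on the exact form of the right-hand side of (\ref{SG}),
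so we cannot simply mollify a solution of (\ref{dual}). We use instead a time
discretization whose error is small in the sense of (\ref{energy}).

Let $P_0$ be convex and Lipschitz, with $\rho_0\in L^p$ and $p<\infty$. Choose
$R_0$ such that $B_{R_0}$ contains $\bar\Omega$ and the support of $\rho_0$,
and put $R=2R_0+3$. Take smooth uniformly convex domains $\Omega_j$ with
$\Omega\subset\Omega_j\subset B_{R_0}$ and $|\Omega_j\setminus\Omega|\to0$. If
$\Omega$ is itself smooth and uniformly convex, take $\Omega_j=\Omega$.

\begin{prop}\label{approx}
There are regular pairs $(\Omega_j,P^j_t)$, $0\le t\le1$, with $\nabla P^j$
continuous and piecewise $C^1$ in $t$, such that:
\begin{enumerate}
\item $\rho^j_0\to\rho_0$ in $L^p$, $\|\rho_t^j\|_{L^p}=\|\rho_0^j\|_{L^p}$,
and $|\int f(\rho_t^j-\rho_s^j)|\le C\|\nabla f\|_{L^\infty}|t-s|$ for all
smooth $f$, with $C$ independent of $j$;
\item with $T$ the operator of the pair $(\Omega_j,P_t^j)$,
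\[
\dt\nabla P^j+D^2P^j\,u^j=J(\nabla P^j-x)+e^j,\qquad
u^j=T\big(J(\nabla P^j-x)\big)+Te^j,
\]
where $\sup_t\,(\|e^j\|_{L^1(\Omega_j)}+\|Te^j\|_{L^1(\Omega_j)})\to0$.
\end{enumerate}
\end{prop}

\pf{Proof} Let $\tilde\rho^j\to\rho_0$ be mollifications supported in
$B_{R_0+1}$. Put $K_j=1+2\sup\tilde\rho^j$ and $\epsilon_j=1/(jK_j)$. On
$\bar B_R$ set $\rho^j_0=c_j\tilde\rho^j+\epsilon_j$, where $c_j\to1$ makes the
mass equal to $|\Omega_j|$. For $j$ large, $\epsilon_j\le\rho_0^j\le K_j$. We
now drop the index $j$ on $\rho$, $P$ and $u$.

Fix $\chi\in C_c^\infty(B_R)$ equal to $1$ on $B_{R-1}$, and a time step
$\tau>0$. For $k\tau\le t\le(k+1)\tau$ we transport $\rho$ by
\[
U=J\nabla\Big[\chi\cdot\Big(\frac{|y|^2}2-\Psi_{k\tau}\Big)\Big].
\]
Here $\nabla\Psi_t$ is the Brenier map from $\rho_t$ to $\Omega_j$, and
$\Psi_t(0)=0$. By induction and Theorem \ref{reg}, on each step $U$ is smooth,
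divergence free and compactly supported in $B_R$. Also $|U|\le C(R)$. This
gives point 1, and $\epsilon_j\le\rho_t\le K_j$. In $B_{R-1}$ the radial
component of $U$ is at most $R_0$. Hence $\rho_t=\epsilon_j$ on
$B_R\setminus B_{R-2}$ for $t\le1$.

The densities of mass $|\Omega_j|$ lying between $\epsilon_j$ and $K_j$ form a
compact set for the distance dual to Lipschitz functions. On this set the map
$\rho\mapsto\nabla\Psi\in C(\bar B_{R-2})$ is continuous. Indeed the Brenier
map is unique, and when convex functions converge to a $C^1$ function their
gradients converge locally uniformly. The map is therefore uniformly
continuous. By point 1 we can choose $\tau=\tau_j$ so small that
\[
E:=U-J(y-\nabla\Psi_t)\quad\text{satisfies}\quad
|E|\le\epsilon_j\ \text{ on }B_{R-2}.
\]
On the rest of $B_R$ we have $|E|\le C$.

Let $e=E(\nabla P)$ and $u=A\,(U(\nabla P)-\dt\nabla P)$. Differentiating
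$\int_{\Omega_j}f(\nabla P_t)=\int f\rho_t$ in time gives
$\int_{\Omega_j}u\cdot\nabla[f(\nabla P)]=0$ for all
$f\in C^\infty(\bar B_R)$. As $\nabla P$ is a diffeomorphism, $u$ is divergence
free and tangent to the boundary. So $u=T(U(\nabla P))$, and we have the
equations of point 2.

Finally $\|e\|_{L^1}=\int\rho|E|\le C\epsilon_j$. By (\ref{energy}) and
(\ref{hess}),
\[
\|Te\|_{L^1}^2\le\int_{B_R}\rho\,\Delta\Psi\ \int_{B_R}\rho\,|E|^2\Delta\Psi
\le CK_j\,(K_j\epsilon_j^2+\epsilon_j)\le C/j .
\]
\fin

\section{Proof of Theorem \ref{main3}}

The theorem follows from two estimates at fixed time. The first holds in both
dimensions.

\begin{prop}\label{L2}
Let $(\Omega,P)$ be a regular pair.
\begin{enumerate}
\item If $F$ is smooth and $K=\frac12(DF-DF^T)$, then
\[
\int_\Omega|TF|^2\le\frac{R^2}2\int_\Omega|A^{1/2}KA^{1/2}|^2 .
\]
In particular $\int|T(Jx)|^2\le R^2\int m(A)$, where
$m(A)=A_{11}A_{22}-A_{12}^2$.
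\item For $\epsilon>0$,
\[
\int_{\{\dist(x,\partial\Omega)>\epsilon\}}|T(J\nabla P)|^2\le
C(R)\Big(1+\frac1\epsilon\Big),\qquad
\int_\Omega|T(J\nabla P)|^2\le C(\Omega,R).
\]
\end{enumerate}
\end{prop}

\begin{prop}\label{static3}
Let $d=3$, $3<p<\infty$ and $1\le q<2(p-1)/(p+1)$. For every regular pair with
$\|\rho\|_{L^p}\le M$,
\begin{equation}\label{static}
\|T(Jx)\|_{L^q(\Omega)}\le C(R,M,p,q).
\end{equation}
\end{prop}

\subsection{Passage to the limit}
We admit the two propositions for the moment, and take the sequence of
Proposition \ref{approx}. By the Ascoli theorem, along a subsequence,
$\rho_t^j$ converges weakly for every $t\in[0,1]$. The limit $\rho_t$ is
supported in $\bar B_R$, is weakly continuous in $t$, and satisfies
$\|\rho_t\|_{L^p}\le\|\rho_0\|_{L^p}$.

Let $\nabla P_t$ be the Brenier map from $\Omega$ to $\rho_t$. The $P^j_t$ are
convex and $R$-Lipschitz, and the Brenier map is unique. Hence
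$\nabla P^j_t\to\nabla P_t$ a.e. in $\Omega$, for each $t$. For the same
reasons $t\mapsto\nabla P_t$ is continuous in $L^1(\Omega)$, and it starts from
$\nabla P_0$.

By Proposition \ref{L2} and (\ref{static}), the fields
\[
u^j-Te^j=T(J\nabla P^j)-T(Jx)
\]
are bounded in $L^\infty(0,1;L^q(\omega))$, for all
$\omega\subset\subset\Omega$ and all admissible $q$. Some of these $q$ exceed
$1$, so a subsequence has a weak limit $u$, which obeys the same bounds. The
maps $\nabla P^j$ converge strongly in every $L^s((0,1)\times\Omega)$ with
$s<\infty$, and $e^j$, $Te^j$ tend to $0$ in $L^1$. We can therefore pass to
the limit in
\[
\dt\nabla P^j+\nabla\cdot(\nabla P^j\otimes u^j)=J(\nabla P^j-x)+e^j,\qquad
\nabla\cdot u^j=0 ,
\]
with the values at $t=0$ and $t=1$ included. If $\Omega_j=\Omega$, the bounds
hold with $\omega=\Omega$, and the identity $\int_\Omega u^j\cdot\nabla\zeta=0$
passes to the limit for all $\zeta\in C^\infty(\bar\Omega)$.

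The function $P_1$ satisfies the same hypotheses as $P_0$. Repeating the
construction on $[1,2]$, $[2,3]$ and so on gives a global solution. \fin

Note that the dimension entered this argument only through (\ref{static}).

\subsection{The bounds at fixed time}

\pf{Proof of Proposition \ref{L2}} Let $w$ be smooth and divergence free, with
$Hw+\nabla\pi=F$. Differentiating, and using the symmetry of $D^2\pi$ and
$D^3P$, we get $H\,Dw=S+K$ with $S$ symmetric. The matrix $Dw$ is thus similar
to $A^{1/2}(S+K)A^{1/2}$, and
\begin{equation}\label{sign}
\tr\big((Dw)^2\big)=|A^{1/2}SA^{1/2}|^2-|A^{1/2}KA^{1/2}|^2 .
\end{equation}
On the other hand $\tr((Dw)^2)=\nabla\cdot((w\cdot\nabla)w)$. Let $\eta$ be
concave, and smooth near $\partial\Omega$, so that $D^2\eta$ is a measure. Two
integrations by parts give
\begin{equation}\label{boch}
\int_\Omega\eta\,\tr\big((Dw)^2\big)=\int_\Omega w\cdot D^2\eta\,w
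+\int_{\partial\Omega}\Big[\eta\;n\cdot(w\cdot\nabla)w
-(w\cdot n)(w\cdot\nabla\eta)\Big].
\end{equation}

For point 1, take $w=TF$ and $\eta=R^2-|x|^2$. On $\partial\Omega$ we have
$w\cdot n=0$, and $n\cdot(w\cdot\nabla)w=-w\cdot(w\cdot\nabla)n\le0$ by
convexity. Hence $2\int|w|^2\le-\int\eta\tr((Dw)^2)$, and (\ref{sign}) gives
the bound. For $F=Jx$ we have $K=J$ and
$|A^{1/2}JA^{1/2}|^2=-\tr(AJAJ)=2m(A)$.

For point 2, observe that $J\nabla P=HJx-\nabla(Jx\cdot\nabla P)$. So
$w=T(J\nabla P)-Jx$ is divergence free, $Hw$ is a gradient, and
$|w\cdot n|\le R$. By (\ref{sign}), $\tr((Dw)^2)\ge0$. If $\eta$ vanishes on
$\partial\Omega$, then (\ref{boch}) gives
\[
-\int_\Omega w\cdot D^2\eta\,w\le R^2\int_{\partial\Omega}|\nabla\eta| .
\]
For the first bound take
$\eta=\min\{R^2-|x|^2,\ R^2\dist(x,\partial\Omega)/\epsilon\}$. Its Hessian is
$-2I$ where $\dist(x,\partial\Omega)>\epsilon$, and
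$|\partial\Omega|\le|\partial B_R|$. For the second bound take a smooth
defining function of $\Omega$ with $D^2\eta\le-I$. \fin

\pf{Proof of Proposition \ref{static3}} For $0\le s\le1$, let $T_s$ be the
operator associated with $P+s|x|^2/2$. Put $A_s=(H+sI)^{-1}$ and
$u_s=T_s(Jx)$. We have $A_s\le A$, $A_s\le I/s$ and $m(A)=rH_{33}$. Therefore
\[
m(A_s)\le\min\{s^{-2},\,rH_{33}\},\qquad \tr A_s\le\min\{3/s,\,\tr A\}.
\]
For $g\ge0$ and $\Lambda>0$, H\"older's inequality gives
\[
\int_\Omega\min\{\Lambda,rg\}\le\Lambda^{1/p}\int_\Omega(rg)^{1-1/p}
\le\Lambda^{1/p}\,\|\rho\|_{L^p}\,\|g\|_{L^1}^{1-1/p}.
\]
We use this with $g=H_{33}$ and with $g=\tr A/r$, which are both bounded in
$L^1$ by (\ref{hess}). With Proposition \ref{L2} we obtain
\begin{equation}\label{us}
\|u_s\|_{L^2}\le Cs^{-1/p},\qquad\int_\Omega\tr A_s\le Cs^{-1/p}.
\end{equation}

Subtracting the equations for $u_{s/2}$ and $u_s$ shows that
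$v=u_{s/2}-u_s$ equals $T_{s/2}(\frac s2u_s)$. The first line of
(\ref{energy}) and the bound $A_{s/2}\le 2I/s$ give
\[
\frac s2\int|v|^2\le\int v\cdot\Big(H+\frac s2I\Big)v\le\frac s2\int|u_s|^2
\le Cs^{1-2/p}.
\]
By the second line of (\ref{energy}) and (\ref{us}), we conclude that
\[
\|v\|_{L^2}\le Cs^{-1/p},\qquad\|v\|_{L^1}\le Cs^{(p-3)/(2p)} .
\]
Interpolation with $\theta=2/q-1$ gives
$\|v\|_{L^q}\le Cs^{(\theta(p-1)-2)/(2p)}$. The exponent is positive precisely
when $q<2(p-1)/(p+1)$. Since $H>0$ on $\bar\Omega$, $u_s\to u_0=T(Jx)$ in $L^2$
as $s\to0$. Summing over $s=2^{-k}$, $k\ge0$, proves (\ref{static}). \fin

\section{Proof of Theorem \ref{main2}}

It is enough to prove (\ref{static}) for $d=2$ and the exponents of Theorem
\ref{main2}. We fix a regular pair with $\|\rho\|_{L^p}\le M$; time plays no
role in this section. Let $\psi_g$ solve $L\psi_g=-g$, with $\psi_g=0$ on
$\partial\Omega$. Then $T(Jx)=-J\nabla\psi_2$, where $\psi_2$ corresponds to
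the constant $g=2$. For smooth $g$, apply Proposition \ref{L2} to
$F=HJ\nabla\psi_g$, for which $TF=J\nabla\psi_g$ and $K=-gJ/2$. We get
\begin{equation}\label{L2g}
\int_\Omega|\nabla\psi_g|^2\le\frac{R^2}4\int_\Omega g^2r .
\end{equation}
This settles the case $p\ge2$, since $\int r=\int\rho^2$. From now on
$3/2<p<2$, and $\kappa=2p-2\in(1,2)$. Thus $\int r^{\kappa/2}\le M^p$.

For $z\in\Omega$, $h>0$ and $s\ge0$ we define
\begin{gather*}
S_h(z)=\{x\in\Omega:\ P(x)\le P(z)+\nabla P(z)\cdot(x-z)+h\},\qquad
b_h(z)=\frac{|S_h(z)|}h,\\
N(z)=\int_\Omega|\nabla_xG(x,z)|\,dx,\qquad E_s=\{G(\cdot,z)>s\}\ni z .
\end{gather*}
We need three propositions. The first uses the fact that the graph of $G$ is a
saddle surface. The second is the energy estimate, applied between two levels
of $G$. The third replaces the covering lemmas for sections, which are not
available without a doubling condition.

\begin{prop}\label{saddle}
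$G$ has no critical point, and $N(z)\le8\pi\int_0^\infty\diam E_s\,ds$.
\end{prop}

\begin{prop}\label{decay}
With $h_k=4R^2\,2^{-k}$,
\[
\int_0^\infty\diam E_s\,ds\le32\sum_{k\ge0}b_{h_k}(z)\,\diam S_{h_k}(z).
\]
\end{prop}

\begin{prop}\label{average}
For $0<h\le4R^2$,
\[
\int_\Omega b_h(z)^\kappa dz\le C\int_\Omega r^{\kappa/2},\qquad
\int_\Omega\diam S_h(z)\,dz\le C(R,M,p)\,h^{(p-1)/(2p)},
\]
where the first constant is absolute.
\end{prop}

\subsubsection*{Proof of (\ref{static}) in the plane}
Let $1<q<\kappa$. Since $\diam S_h\le2R$, Proposition \ref{average} and
H\"older's inequality give $\|b_h\diam S_h\|_{L^q}\le Ch^\gamma$ for some
$\gamma>0$. By Propositions \ref{saddle} and \ref{decay}, $\|N\|_{L^q}\le C$.

Given $\lambda\ge1$, write $2=g+g'$ with $g,g'$ smooth and non-negative, $g$
supported in $\{r\le2\lambda^2\}$ and $g'$ in $\{r\ge\lambda^2\}$. By
(\ref{L2g}),
\[
\|\nabla\psi_g\|_{L^2}^2\le C\int_{\{r\le2\lambda^2\}}r\le C\lambda^{2-\kappa}.
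\]
By the representation formula,
\[
\|\nabla\psi_{g'}\|_{L^1}\le2\int_{\{r\ge\lambda^2\}}N\le
C\,|\{r\ge\lambda^2\}|^{1-1/q}\le C\lambda^{-\kappa(1-1/q)}\le C\lambda^{1-q}.
\]
Chebyshev's inequality gives
$|\{|\nabla\psi_2|>2\lambda\}|\le C\lambda^{-q}$. As $q<\kappa$ is arbitrary,
this proves (\ref{static}), and Theorem \ref{main2} follows. \fin

\pf{Proof of Proposition \ref{saddle}} Translate so that $z=0$. For
$\nu=(\cos\theta,\sin\theta)$, let $x_\nu$ be the point of $\partial\Omega$
with outer normal $\nu$, and let $t_\nu=|\nabla G(x_\nu)|$. Thus
$\nabla G(x_\nu)=-t_\nu\nu$.

\medskip\noindent{\it Step 1: the gradient map.} Let $\xi=-t\nu$, with $t\ge0$
and $t\ne t_\nu$. Along $\partial\Omega$ the field $\nabla G-\xi$ has degree
$1$ if $t<t_\nu$, and degree $0$ if $t>t_\nu$. On a small circle around $0$ it
has degree $1$, by (\ref{pole}). Its zeros are the critical points of
$G-\xi\cdot x$, which solves $Lv=0$. By Lemma \ref{rado} there is no zero if
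$t<t_\nu$, and there is exactly one if $t>t_\nu$.

In particular $G$ has no critical point, and each level set
$\gamma_s=\partial E_s$ is a smooth closed curve. We define $x(t,\theta)$ to be
$x_\nu$ if $t<t_\nu$, and the unique zero if $t>t_\nu$. We put
$a(t,\theta)=x(t,\theta)\cdot\nu$.

\medskip\noindent{\it Step 2: an integral identity.} We claim that
\begin{equation}\label{ident}
N(0)=\frac12\int_0^{2\pi}\!\!\int_0^\infty a(t,\theta)^2\,dt\,d\theta .
\end{equation}
In this step, regard $t$, $\theta$ and $a=x\cdot\nu$ as functions of
$x\in\bar\Omega\setminus\{0\}$, through $\nabla G=-t\nu$. Along $\gamma_s$,
oriented counterclockwise and with arc length $l$, we have
$d(x\cdot J\nu)=dl-a\,d\theta$. Hence the length of $\gamma_s$ is
$\oint a\,d\theta$, and the coarea formula gives
$N(0)=-\int_\Omega a\,dG\wedge d\theta$.

Consider the form $\beta=\frac12a^2t\,d\theta$. We have
$t\,da\wedge d\theta=-dG\wedge d\theta$ and
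$t\,dt\wedge d\theta=\det D^2G\,dx$. Therefore
\[
d\beta=\frac{a^2\det D^2G}{2t}\,dx-a\,dG\wedge d\theta .
\]
By (\ref{pole}), both terms are $O(1/|x|)$ near $0$, and the integral of
$\beta$ over $\partial B_\epsilon$ is $O(\epsilon)$. As $\det D^2G\le0$,
Stokes' formula gives
\[
N(0)=\frac12\int_0^{2\pi}(x_\nu\cdot\nu)^2t_\nu\,d\theta
+\frac12\int_\Omega\frac{a^2}{t}\,|\det D^2G|\,dx .
\]
The first term is the part $t<t_\nu$ of (\ref{ident}). By Step 1 and the change
of variables $\xi=\nabla G$, the second term is the part $t>t_\nu$.

\medskip\noindent{\it Step 3: a pointwise bound.} Fix $t>0$ and $\theta$, with
$t\ne t_\nu$, and write $x_0=x(t,\theta)$, $a=a(t,\theta)$. We claim that
\begin{equation}\label{point}
\diam E_{t|a|/2}\ge|a|/2 .
\end{equation}
We may suppose that $a\neq0$. Put $\ell(x)=G(x_0)+t(a-x\cdot\nu)$ and
$v=G-\ell$.

Let first $t<t_\nu$. Then $a>0$, $\ell\ge0$ on $\bar\Omega$, and $v>0$ at the
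points $x_0-\epsilon\nu$ for small $\epsilon>0$. Since $v\le0$ on
$\partial\Omega$, the maximum principle forces the component of $\{v>0\}$
containing these points to contain $0$. That component therefore has a point
with $x\cdot\nu=a/2$. At this point $G>\ell=ta/2$, and (\ref{point}) follows.

Let now $t>t_\nu$, so that $v(x_0)=0$ and $\nabla v(x_0)=0$. Suppose that
(\ref{point}) fails. Then $G\le t|a|/2$ outside $B_{|a|/2}$. Define
\[
\Omega'=\begin{cases}\Omega\cap\{\ell>0\}\cap\{x\cdot\nu>a/2\}&\text{if }a>0,\\
\Omega\cap\{\ell>0\}&\text{if }a<0.\end{cases}
\]
This set is convex and contains $x_0$. Its closure does not contain $0$. This
is clear if $a>0$; if $a<0$ it holds because $G(x_0)\le t|a|/2$, which gives
$\{\ell>0\}\subset\{x\cdot\nu<a/2\}$.

On $\partial\Omega'\cap\{\ell>0\}$ we have $v<0$. Indeed $v=-\ell$ on
$\partial\Omega$, and if $a>0$ then $G\le ta/2<\ell$ on the line
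$x\cdot\nu=a/2$. The rest of $\partial\Omega'$ is
$\bar\Omega\cap\{\ell=0\}$, which is a segment, a point or empty. There $v=G$,
which is positive exactly on the open chord $\Omega\cap\{\ell=0\}$. So the sets
$\{v>0\}$ and $\{v<0\}$ meet $\partial\Omega'$ in connected or empty sets. This
contradicts Lemma \ref{rado}, and proves (\ref{point}).

\medskip\noindent{\it Step 4: conclusion.} By (\ref{point}),
$|a(t,\theta)|>\lambda$ implies $\diam E_{t\lambda/2}>\lambda/2$. Hence, for
each $\theta$,
\begin{align*}
\int_0^\infty a^2\,dt&=\int_0^\infty2\lambda\,|\{t:|a|>\lambda\}|\,d\lambda\\
&\le4\int_0^\infty|\{s:\diam E_s>\lambda/2\}|\,d\lambda
=8\int_0^\infty\diam E_s\,ds .
\end{align*}
Together with (\ref{ident}), this proves the proposition. \fin

\pf{Proof of Proposition \ref{decay}} Define the non-increasing functions
\[
Q(s)=\sup\{(x-x')\cdot(y-y'):\ x,x'\in E_s,\ y,y'\in\nabla P(E_s)\}
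\]
and $W(s)=\diam\nabla P(E_s)$. We have $Q(0)\le h_0$. By convexity of $P$,
$\conv E_s\subset S_{Q(s)}(z)$. We claim that for $\sigma>0$,
\begin{equation}\label{Q}
Q(s+\sigma)^2\le\frac{16}{\pi\sigma}\,|\conv E_s|\,Q(s).
\end{equation}
A linear change of variables of determinant $1$ preserves $Q$ and areas. It
also sends $G$ to the Green function of the transformed pair. By John's lemma
we may therefore assume that $\conv E_s$ contains a disc of some radius
$\varrho$, and has diameter at most $4\varrho$. Then
\[
Q(s)\ge2\varrho W(s),\qquad Q(s+\sigma)\le4\varrho W(s+\sigma).
\]
On each line parallel to $e_i$, the integral of $\partial_{ii}P$ over $E_s$ is
at most $W(s)$. Hence $\int_{E_s}\tr H\le8\varrho W(s)\le4Q(s)$.

For $s<s'<s+\sigma$, the closed curve $\nabla P(\gamma_{s'})$ bounds
$\nabla P(E_{s'})$, so its length is at least $2W(s+\sigma)$. Let
$\Sigma=\{s<G<s+\sigma\}$. Testing the equation of $G$ with a truncation of $G$
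gives $\int_\Sigma J\nabla G\cdot HJ\nabla G=\sigma$. The coarea formula and
the Cauchy-Schwarz inequality now yield
\[
2\sigma W(s+\sigma)\le\int_\Sigma|HJ\nabla G|
\le\sigma^{1/2}\Big(\int_{E_s}\tr H\Big)^{1/2}\le2\big(\sigma Q(s)\big)^{1/2}.
\]
Thus $Q(s+\sigma)^2\le16\varrho^2Q(s)/\sigma$, which implies (\ref{Q}).

Set $s_0=0$ and $s_{k+1}=s_k+32\,b_{h_k}(z)$. If $Q(s_k)\le h_k$, then
(\ref{Q}) gives $Q(s_{k+1})^2\le h_k^2/(2\pi)\le h_{k+1}^2$. By induction,
$E_s\subset S_{h_k}(z)$ for all $s\ge s_k$. Since $P$ is smooth and $H(z)>0$,
$b_h(z)$ has a positive limit as $h\to0$. So $s_k\to\infty$, and the
proposition follows by integrating over the intervals $[s_k,s_{k+1}]$. \fin

\pf{Proof of Proposition \ref{average}} Fix $h$. For $z\in\Omega$ write
$S(z)=S_h(z)$ and $\tilde P=P-P(z)-\nabla P(z)\cdot(x-z)$, so that
$\tilde P\ge0$ on $\Omega$ and $\tilde P\le h$ on $S(z)$. John's lemma gives a
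point $c$ and a centered open ellipse $\mathcal E$ with
$c+\mathcal E\subset S(z)\subset c+2\bar{\mathcal E}$. Put
$S'(z)=c+\mathcal E/2$.

For $x\in S'(z)$ and $e\in\mathcal E$, convexity gives
$|\nabla\tilde P(x)\cdot e|\le2h$. Hence
\[
\int_{S'(z)}\det H=|\nabla\tilde P(S'(z))|\le\frac{4\pi^2h^2}{|\mathcal E|} .
\]
The mean of $1/r=\det H$ on $S'(z)$ is therefore at most $(16\pi/b_h(z))^2$. By
Jensen's inequality,
\begin{equation}\label{jensen}
b_h(z)^\kappa\le\frac C{|S(z)|}\int_{S'(z)}r^{\kappa/2}\,dx .
\end{equation}

We integrate (\ref{jensen}) in $z$ and exchange the integrals. For
$x\in\Omega$, consider the symmetric convex set
\[
Z(x)=\{v:\ x\pm v\in\Omega,\ P(x+v)+P(x-v)-2P(x)\le2h\}.
\]
Suppose that $x\in S'(z)$. Then $\mathcal E/2\subset Z(x)$, so
$z\in x+5\bar Z(x)$. Moreover $\tilde P(x+v)\le2h+2\tilde P(x)\le4h$ for
$v\in Z(x)$. This gives $x+Z(x)\subset S_{4h}(z)\subset z+4(S(z)-z)$, and so
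$|Z(x)|\le16|S(z)|$. Consequently
\[
\int_{\{z:\ x\in S'(z)\}}\frac{dz}{|S(z)|}\le25\,|Z(x)|\cdot\frac{16}{|Z(x)|}=400 ,
\]
and the first inequality follows.

For the second, let $y=\nabla P(z)$, $|e|=1$ and $\lambda>0$. For $x\in S(z)$,
the definition of $\Psi$ gives
$\Psi(y\pm\lambda e)\ge\Psi(y)\pm\lambda x\cdot e-h$. The width of $S(z)$ in
the direction $e$ is thus at most $g(y)+2h/\lambda$, where
\[
g(y)=\frac{\Psi(y+\lambda e)+\Psi(y-\lambda e)-2\Psi(y)}\lambda\in[0,2R].
\]
Integrating first along lines parallel to $e$, we find
$\int_{B_R}g\le4R^2\lambda$. By H\"older's inequality,
\[
\int_\Omega g(\nabla P(z))\,dz=\int g\rho\le CM\lambda^{1-1/p}.
\]
It remains to take $\lambda=h^{1/2}$ and to add the estimates for $e=e_1$ and
$e=e_2$. \fin

\section{Counter-examples}

We prove Theorem \ref{non}, using potentials of Pogorelov type. The system is
invariant when $x$ and $\nabla P$ are translated by the same vector, so we may
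assume that $0\in\Omega$. Write $x=(x',x_d)$ and let
\[
P_0(x)=|x_d|^a\,(c+|x'|^2),\qquad a>4-d .
\]

\medskip\noindent{\bf The dual density.} Since $a>1$, $P_0$ is $C^1$. For
$x_d\neq0$ we have $D^2_{x'}P_0=2|x_d|^aI$, and the Schur complement of this
block in $D^2P_0$ is
\[
|x_d|^{a-2}\big[a(a-1)(c+|x'|^2)-2a^2|x'|^2\big].
\]
For $c$ large, $P_0$ is therefore convex on $\Omega$, $\nabla P_0$ is injective
on $\Omega\cap\{x_d\ne0\}$, and $\det D^2P_0$ is comparable to $|x_d|^{da-2}$.
Thus $\rho_0\in L^p$ if $(da-2)(p-1)<1$. For the values of $p$ in Theorem
\ref{non}, this holds when $a$ is close enough to $4-d$. We fix such an $a$,
and put $\beta=a+d-3>1$.

\medskip\noindent{\bf Non-existence.} Suppose that $(P,u)$ is a weak Eulerian
solution on $[0,T)$. Choose $\epsilon>0$ such that
$\omega=\{|x'|<\epsilon,\ |x_d|<\epsilon\}\subset\subset\Omega$. Let $M$ bound
$\|u_t\|_{L^1(\omega)}$ for almost all small $t$. The $P_t$ are convex and
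$P_0$ is $C^1$, so $\nabla P_t\to\nabla P_0$ in $L^\infty(\omega)$ as $t\to0$.

Fix $\zeta_0\in C_c^\infty(\{|x'|<\epsilon\}\times(1,2))$ with integral $1$.
For $0<w<\epsilon/4$ put $\zeta(x)=\zeta_0(x',x_d/w)$ and
$\varphi=J\nabla\zeta$. The field $\varphi$ is divergence free, so
$\int\nabla P_t\cdot\varphi=0$ for all $t$. Definition \ref{weak} then gives,
for a.e. $t$ and every $\Gamma\in C_c^\infty(\omega)$,
\[
\int J(\nabla P_t-x)\cdot\varphi=-\int u_t\cdot(V_t-\nabla\Gamma),\qquad
(V_t)_i=\nabla P_t\cdot\partial_i\varphi .
\]
Letting $t\to0$ we obtain
\begin{equation}\label{contra}
\Big|\int J(\nabla P_0-x)\cdot\varphi\Big|\le M\,\|V_0-\nabla\Gamma\|_{L^\infty}.
\end{equation}

The field $V_0$ is smooth and supported in $\{w<x_d<2w\}$. There
$\nabla_{x'}P_0=O(w^a)$ and $\partial_dP_0=O(w^{a-1})$. If $d=2$, then
$\varphi_1=O(1/w)$ and $\varphi_2=O(1)$. If $d=3$, then $\varphi=O(1)$ and
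$\varphi_3=0$. A derivative in $x_d$ costs a factor $1/w$, and a derivative in
$x'$ costs nothing. In both cases we find
\[
(V_0)_i=O(w^\beta)\quad(i<d),\qquad
|(V_0)_d|+|\nabla_{x'}(V_0)_d|=O(w^{\beta-1}).
\]
Take $\chi\in C_c^\infty(-\epsilon,\epsilon)$ equal to $1$ on $[0,\epsilon/2]$,
and
\[
\Gamma(x)=\chi(x_d)\int_{-\infty}^{x_d}(V_0)_d(x',s)\,ds .
\]
Then $\nabla\Gamma$ cancels the large component of $V_0$, and
$\|V_0-\nabla\Gamma\|_{L^\infty}=O(w^\beta)$. On the other hand,
\[
\int J(\nabla P_0-x)\cdot\varphi=\int(2-\partial_{11}P_0-\partial_{22}P_0)\,\zeta
=2w+O(w^\beta).
\]
Since $\beta>1$, this contradicts (\ref{contra}) for small $w$. Theorem
\ref{non} is proved. \fin

\begin{thebibliography}{99}
\bibitem{ACDF1} L. Ambrosio, M. Colombo, G. De Philippis, A. Figalli,
Existence of Eulerian solutions to the semigeostrophic equations in physical
space: the 2-dimensional periodic case, \emph{Comm. Partial Differential
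Equations} 37 (2012), 2209--2227.
\bibitem{ACDF2} L. Ambrosio, M. Colombo, G. De Philippis, A. Figalli, A global
existence result for the semigeostrophic equations in three dimensional convex
domains, \emph{Discrete Contin. Dyn. Syst.} 34 (2014), 1251--1268.
\bibitem{BB} J.-D. Benamou, Y. Brenier, Weak existence for the semigeostrophic
equations formulated as a coupled Monge-Amp\`ere/transport problem,
\emph{SIAM J. Appl. Math.} 58 (1998), 1450--1461.
\bibitem{Br} Y. Brenier, Polar factorization and monotone rearrangement of
vector-valued functions, \emph{Comm. Pure Appl. Math.} 44 (1991), 375--417.
\bibitem{Ca1} L. Caffarelli, The regularity of mappings with a convex
potential, \emph{J. Amer. Math. Soc.} 5 (1992), 99--104.
\bibitem{Ca2} L. Caffarelli, Boundary regularity of maps with convex
potentials II, \emph{Ann. of Math.} 144 (1996), 453--496.
\bibitem{CG} L. Caffarelli, C. Guti\'errez, Properties of the solutions of the
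linearized Monge-Amp\`ere equation, \emph{Amer. J. Math.} 119 (1997), 423--465.
\bibitem{CGLWZ} G. Cui, C. Gu, N. Q. Le, L. Wang, B. Zhou, Global H\"older
estimates for linearized Monge-Amp\`ere equations in divergence form with
applications to dual semigeostrophic equations and periodic homogenization,
arXiv:2610.02071.
\bibitem{Cu} M. Cullen, \emph{A mathematical theory of large-scale
atmosphere/ocean flow}, Imperial College Press, 2006.
\bibitem{CF} M. Cullen, M. Feldman, Lagrangian solutions of semigeostrophic
equations in physical space, \emph{SIAM J. Math. Anal.} 37 (2006), 1371--1395.
\bibitem{DF} G. De Philippis, A. Figalli, $W^{2,1}$ regularity for solutions
of the Monge-Amp\`ere equation, \emph{Invent. Math.} 192 (2013), 55--69.
\bibitem{FLL} J. Faria, M. Lopes Filho, H. Nussenzveig Lopes, Weak stability
of Lagrangian solutions to the semigeostrophic equations, \emph{Nonlinearity}
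22 (2009), 2521--2539.
\bibitem{FT} M. Feldman, A. Tudorascu, On Lagrangian solutions for the
semi-geostrophic system with singular initial data, \emph{SIAM J. Math. Anal.}
45 (2013), 1616--1640.
\bibitem{HZ} B.-X. Han, Z.-N. Zhu, Transport stability and Wasserstein
proximal maps: a coupled Bochner approach, arXiv:2611.40681.
\bibitem{HW} P. Hartman, A. Wintner, On the local behavior of solutions of
non-parabolic partial differential equations, \emph{Amer. J. Math.} 75 (1953),
449--476.
\bibitem{Le} N. Q. Le, H\"older regularity of the 2D dual semigeostrophic
equations via analysis of linearized Monge-Amp\`ere equations, \emph{Comm.
Math. Phys.} 360 (2018), 271--305.
\bibitem{LM} C. Letrouit, T. Manole, Sharp stability of Brenier potentials and
its link to Poincar\'e inequalities, arXiv:2610.37659.
\bibitem{Lo} G. Loeper, On the regularity of the polar factorization for time
dependent maps, \emph{Calc. Var. Partial Differential Equations} 22 (2005),
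343--374.
\bibitem{Mo} C. Mooney, Some counterexamples to Sobolev regularity for
degenerate Monge-Amp\`ere equations, \emph{Anal. PDE} 9 (2016), 881--891.
\bibitem{MS} C. Mooney, A. Sen, Regularity theory for the equation
$\det(D^2u)=f(u)$ in two dimensions, arXiv:2611.06978.
\bibitem{OA} OpenAI, Sharp one-third stability of Brenier maps, preprint,
September 2026.
\bibitem{TW} G.-J. Tian, X.-J. Wang, A class of Sobolev type inequalities,
\emph{Methods Appl. Anal.} 15 (2008), 263--276.
\bibitem{U} J. Urbas, On the second boundary value problem for equations of
Monge-Amp\`ere type, \emph{J. Reine Angew. Math.} 487 (1997), 115--124.
\end{thebibliography}

\end{document}
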